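\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sm}{\setminus}
\newcommand{\wt}{\widetilde}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\TopSpin}{\mathrm{TopSpin}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\ind}{ind}

\title[Homotopically trivial, stably smoothable homeomorphisms]{Non-smoothable homeomorphisms of $4$-manifolds that are homotopically trivial and stably smoothable}
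\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct self-homeomorphisms of closed, smooth $4$-manifolds that are homotopic to the identity and become smoothable after stabilising with copies of $S^2\times S^2$, but are not isotopic, or even pseudo-isotopic, to a diffeomorphism in any smooth structure. The obstruction is a divisibility theorem for the spin bordism class of a smooth mapping torus over the Klein bottle. As a second application, we find a $2$-sphere bundle $Y$ over a surface and a smooth structure on $Y\times[0,1]$ that is standard near the boundary but is not a product.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}

An orientation-preserving self-homeomorphism $f$ of a closed, connected, oriented, smooth $4$-manifold $X$ is \emph{smoothable} if it is isotopic to a diffeomorphism. It is \emph{stably smoothable} if $f\#\Id$ is smoothable on $X\#k(S^2\times S^2)$ for some $k$.

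Two reasons for non-smoothability are known. Gauge theory can show that no diffeomorphism acts on (possibly twisted) homology in the way that $f$ does. The Casson--Sullivan invariant $\cs(f)\in H^3(X;\Z/2)$ can show that $f$ is not even stably smoothable. Neither applies to a stably smoothable homeomorphism that is homotopic to the identity, and when $X$ is simply-connected every such homeomorphism is isotopic to the identity \cite{Per86,Qui86,GGH23}. Our main result is that in general it need not be smoothable.

\begin{thm}\label{thm:1}
There are closed, connected, spin, smooth $4$-manifolds $\{X_n\}_{n\geq1}$, pairwise not homotopy equivalent, and homeomorphisms $f_n\colon X_n\to X_n$ such that:
\begin{enumerate}
\item $f_n$ is homotopic to the identity;
\item $\cs(f_n)=0$ and $f_n$ is stably smoothable;
\item there is no smooth structure on $X_n$ for which $f_n$ is isotopic, or pseudo-isotopic, to a diffeomorphism.
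\end{enumerate}
\end{thm}

The manifold $X_1$ is obtained from $\#^3(S^1\times S^3)$ by surgery on one circle, and it has $b_2=0$. We take $X_n=\#^nX_1$. Pulling back the smooth structure by $f_n$ gives a second smooth structure which is stably isotopic to the first, and diffeomorphic to it by a map homotopic to the identity, but is not isotopic to it.

Our second result concerns the smooth $s$-cobordism theorem. If $X$ is closed and simply-connected, then every smooth structure on $X\times[0,1]$ that is standard near the boundary is diffeomorphic to the product \cite{Kre01}. This also fails in general.

\begin{thm}\label{thm:2}
Let $Y$ be the boundary of a tubular neighbourhood of $\#^3\mathbb{RP}^2$ in $\R^5$. There is a smooth structure on $Y\times[0,1]$, standard near the boundary, that is not diffeomorphic to the product. Identifying its two ends gives a smooth manifold that is homeomorphic to $Y\times S^1$ and admits no smooth fibration over the circle.
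\end{thm}

Both theorems follow from one constraint on smooth fibre bundles. Throughout, $K$ is the Klein bottle. For a space $X$ with a map to $K$, we write $\wt X\to X$ for the pull-back of the orientation double cover of $K$.

\begin{thm}\label{thm:3}
Let $E\to S^1$ be a smooth fibre bundle whose fibre is a closed, connected $4$-manifold $X$. Suppose that $E$ has a spin structure, and let $u\colon E\to K$ be a map such that $b_2(\wt X)=0$. Then $[E,u]$ is divisible by two in $\Omega_5^{\Spin}(K)\cong\Z\oplus\Z/2$.
\end{thm}

The element of order two in $\Omega_5^{\Spin}(K)$ vanishes in topological spin bordism. Theorem~\ref{thm:3} says in particular that no such bundle represents it.

\subsection{Background}

Non-smoothable homeomorphisms detected by gauge theory go back to Friedman--Morgan \cite{FM88} and Donaldson \cite{Don90}. Many more come from the Seiberg--Witten equations for families \cite{Bar21,KT22,KN23}. Galvin and Ladu \cite{GL23}, whose paper is our starting point, found examples on $4$-manifolds with boundary that act trivially on homology. They detect them by the action on the homology of a larger, closed manifold, so their examples are not homotopic to the identity relative to the boundary. Cha \cite{Cha26} constructed stably smoothable, homologically trivial homeomorphisms of Enriques surfaces and many Dolgachev surfaces. These are not homotopic to the identity, and their smoothability is left open there.

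Galvin \cite[Thm.~1.9]{Gal24} produced non-smoothable homeomorphisms that are homotopic to the identity. They have $\cs\neq0$, so they stay non-smoothable after stabilisation. To our knowledge, Theorem~\ref{thm:1} gives the first homotopically trivial examples with $\cs=0$. The construction of our homeomorphisms is a special case of Galvin's surgery construction. We carry it out in a submanifold whose Casson--Sullivan class dies in $X$. What is new is the obstruction that survives. We also show that $\cs(f)=0$ implies stable smoothability (Proposition~\ref{prop:stable}). The version recorded in \cite{Gal24,GOP26}, due to Freedman and Quinn, gives only a stable pseudo-isotopy.

Orson, Powell and Randal-Williams \cite{OPR25} observed that torsion in $H_1$ separates smooth from topological pseudo-isotopy, and Lemma~\ref{lem:bordism}(2) is a bordism form of their observation. They also showed that, after stabilising $X$, every class in $H_2(X;\Z/2)$ is the Kirby--Siebenmann invariant of a topological pseudo-isotopy between diffeomorphisms \cite[Thm.~F]{OPR25}. Theorem~\ref{thm:2} shows that the stabilisation is necessary.

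The proof of Theorem~\ref{thm:3} uses the finite-dimensional approximation of Furuta and Bauer \cite{Fur01,BF04}. We take a path of flat $Sp(1)$-connections on $K$ that joins two central connections. Its first and last thirds are abelian, and there we use the ordinary Seiberg--Witten equations on $X$. The middle third leads to the $\mathrm{Pin}^-(2)$, or real, equations of \cite{TW09,Nak13,Miy23}. At each time, the family over $S^1$ gives an element of $\pi_1^s=\Z/2$, as in \cite{KM20,LM21}. The difficulty is that the equations change at two junctions, where this element may jump. Both sets of equations are fixed loci of the Seiberg--Witten equations on $\wt X$. Using a symmetry group of order $16$, we show that the two jumps are equal. The result may be viewed as a torsion analogue of the Seiberg--Witten lift of the Rochlin invariant in \cite{MRS11}.

\subsection{Outline}

Section~\ref{sec:top} constructs the homeomorphisms and deals with stable smoothability. Section~\ref{sec:loops} contains the equivariant homotopy theory, and Section~\ref{sec:div} uses it to prove Theorem~\ref{thm:3}. In Section~\ref{sec:examples} we give a sufficient condition for non-smoothability and prove Theorem~\ref{thm:1}. Theorem~\ref{thm:2} is proved in Section~\ref{sec:cob}.

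\section{Homeomorphisms and their mapping tori}\label{sec:top}

\subsection{Spin bordism in dimension five}

Let $M_8$ be Freedman's closed $E_8$-manifold. We recall the following facts \cite[Sec.~9]{KT90}, \cite[Sec.~10.2]{FQ90}. The map $\Omega_i^{\Spin}\to\Omega_i^{\TopSpin}$ is an isomorphism for $i\leq3$, and $\Omega_3^{\Spin}=\Omega_5^{\Spin}=0$. The groups $\Omega_4^{\Spin}$ and $\Omega_4^{\TopSpin}$ are infinite cyclic, generated by $K3$ and $M_8$ respectively, and $[K3]$ maps to $-2[M_8]$.

Let $Z$ be a connected CW complex and $M$ a closed spin $4$-manifold. Represent $\delta\in H_1(Z)$ by a map from the circle with its bounding spin structure, and write $[M\times\delta]$ for the bordism class of $M\times S^1\to S^1\to Z$. This class is additive in $\delta$.

\begin{lem}\label{lem:bordism}
\leavevmode
\begin{enumerate}
\item If $\dim Z\leq2$, then $\delta\mapsto[K3\times\delta]$ is an isomorphism $H_1(Z)\to\Omega_5^{\Spin}(Z)$.
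\item For any $Z$, every element in the kernel of $\Omega_5^{\Spin}(Z)\to\Omega_5^{\TopSpin}(Z)$ has the form $[K3\times\delta]$ with $2\delta=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\dim Z\leq 2$. In the Atiyah--Hirzebruch spectral sequence of either theory, no differential enters or leaves $H_1(Z;\Omega_4)$. In the smooth theory this is the only non-zero term of total degree five, which proves (1). In the topological theory we see that $\delta\mapsto[M_8\times\delta]$ is injective. As $[K3\times\delta]$ maps to $-[M_8\times2\delta]$, this proves (2) for such $Z$.

In general, let $\mathcal C$ be the cofibre of $\mathrm{MSpin}\to\mathrm{MTopSpin}$. The kernel in question is the image of $\mathcal C_6(Z)$. Since $\mathcal C$ is $3$-connected, $\mathcal C_6(Z,Z^{(2)})=0$, so $\mathcal C_6(Z^{(2)})\to\mathcal C_6(Z)$ is onto. Hence the kernel for $Z$ is the image of the kernel for its $2$-skeleton $Z^{(2)}$.
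\end{proof}

We fix the presentation
\[
\Gamma:=\pi_1(K)=\langle x,y\mid x^2=y^2\rangle,
\]
in which $x$ and $y$ reverse orientation. By Lemma~\ref{lem:bordism}, $\Omega_5^{\Spin}(K)\cong H_1(K)\cong\Z\oplus\Z/2$. The non-zero torsion element is $x-y$, and it is not divisible by two.

\subsection{Homeomorphisms from elements of order two}

The Casson--Sullivan invariant of a homeomorphism $f$ of smooth $4$-manifolds is the Kirby--Siebenmann invariant of its mapping cylinder, relative to the boundary. We write $T_f$ for the mapping torus of a self-homeomorphism $f$. The next proposition follows \cite[Sec.~4]{Gal24}, except that we keep track of the bordism class of $T_f$.

\begin{prop}\label{prop:construction}
Let $X$ be a closed, connected, spin, smooth $4$-manifold, and let $c\in\pi_1(X)$ have order two. Then there is a homeomorphism $f\colon X\to X$, homotopic to the identity, such that:
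\begin{enumerate}
\item if $[c]=0$ in $H_1(X;\Z/2)$, then $\cs(f)=0$;
\item for some spin structure on $T_f$ and some retraction $r\colon T_f\to X$ onto a fibre, we have $[T_f,r]=[M_8\times c]$ in $\Omega_5^{\TopSpin}(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $S^1\times D^3\subset X$ with core representing $c$. A curve on its boundary representing $c^2$ bounds an immersed disc in the complement. Push the double points off the boundary of the disc; this changes the curve only by a homotopy. Adding a neighbourhood of the resulting embedded disc to $S^1\times D^3$, we obtain a compact, smooth submanifold $N\subset X$ with $\pi_1(N)=\Z/2$, generated by $c$.

Take a neighbourhood $S^1\times D^4$ of $c$ in the interior of $N\times[0,1]$, framed so that $S^1$ gets the bounding spin structure. Replace it by $S^1\times(M_8\sm\Int D^4)$, and call the result $W_0$. The stable normal bundle of $M_8$ is trivial away from a point, so it is pulled back under a degree one map $M_8\to S^4$. This gives a degree one normal map $W_0\to N\times[0,1]$ that is the identity on the boundary and whose target bundle is spin.

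We have $L_5^s(\Z[\Z/2])=0$ \cite[Thm.~13A.1]{Wal99}. Hence $W_0$ is normally bordant, relative to the boundary, to a simple homotopy equivalence $W\to N\times[0,1]$. Then $W$ is an $s$-cobordism with finite fundamental group. By \cite[Thm.~7.1A]{FQ90} there is a homeomorphism $N\times[0,1]\to W$ that is the identity on $N\times\{0\}\cup\partial N\times[0,1]$. Let $f$ be its restriction to $N\times\{1\}$. The composition $N\times[0,1]\to W\to N$ is a homotopy from the identity to $f$ relative to $\partial N$. Extend $f$ to $X$ by the identity. The Poincar\'e dual of $\cs(f)$ comes from $H_1(N;\Z/2)$, which proves (1).

The mapping torus $T_f$ is obtained from $X\times S^1$ by replacing $N\times[0,1]$ with $W$. Let $r$ be the composition $T_f\to X\times S^1\to X$. Let $E_0$ be obtained in the same way from $W_0$. The normal bordism extends by a product to a normal bordism over $X\times S^1$ from $E_0$ to $T_f$. Its target bundle is spin, and $E_0\to X\times S^1$ is an isomorphism on $H^1(-;\Z/2)$. So every spin structure on $E_0$ extends over this bordism.

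Finally, $E_0$ is the sum of $X\times S^1$ and $M_8\times S^1$ along a circle. Give both products the bounding spin structure on $S^1$. Then $E_0$ is spin bordant over $X$ to their disjoint union. As $X\times S^1$ bounds $X\times D^2$, we obtain (2). Signs do not matter, because $2[c]=0$.
\end{proof}

\subsection{Stable smoothability}

Let $h\colon M\to M'$ be an orientation-preserving homeomorphism of closed, connected, oriented, smooth $4$-manifolds. To form $h\#\Id$, one first isotopes $h$ so that it identifies given smooth balls in $M$ and $M'$. Two such isotopies differ by a loop of topological embeddings of $\R^4$ in $M'$. Since $\mathrm{Top}(4)/O(4)$ is $2$-connected \cite[Thm.~8.7A]{FQ90}, this loop is homotopic to a loop of smooth embeddings. By isotopy extension, the two stabilisations differ by a diffeomorphism, up to isotopy. So stable smoothability does not depend on the choice. It is therefore preserved by compositions and inverses, and it holds for $h$ if and only if it holds for $h\#\Id$.

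We will use the following results.
\begin{enumerate}
\item[(S1)] A compact, connected $4$-manifold with $\ks=0$ is smoothable after stabilisation. A homeomorphism of compact, connected, smooth $4$-manifolds with $\cs=0$ is, after stabilisation, pseudo-isotopic to a diffeomorphism relative to the boundary \cite[Sec.~8.6]{FQ90}, \cite[Prop.~2.23]{Gal24}.
\item[(S2)] For compact, simply-connected $4$-manifolds, topological pseudo-isotopy relative to the boundary implies isotopy \cite{Per86,Qui86,GGH23}.
\item[(S3)] Suppose that two smooth structures on a connected, open $4$-manifold $M$ have zero difference class in $H^3(M;\Z/2)$. Then they are the ends of a smooth structure on $M\times[0,1]$ for which the projection to $[0,1]$ is a submersion \cite{LT84}, \cite[Sec.~8.7]{FQ90}.
\end{enumerate}

\begin{lem}\label{lem:local}
Let $h\colon M\to M'$ be as above. Suppose that $h$ restricts to a diffeomorphism on the complement of a compact, simply-connected topological submanifold $A$ whose boundary is a bicollared $3$-sphere. Then $h$ is stably smoothable.
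\end{lem}

\begin{proof}
Let $U$ be the union of $A$ and an open exterior collar. Choose a compact, connected, smooth submanifold $Z\subset U$ with $A\subset\Int Z$. The group $\pi_1(Z)$ is normally generated by finitely many disjoint smooth circles in $\Int Z\sm A$. As $U\sm A$ is simply-connected, these circles are smoothly isotopic in $U\sm A$ to standard circles in a ball. So, with suitable framings, surgery on the circles and on their images in $M'$ turns $h$ into a stabilisation of $h$.

We may therefore assume that $Z$ is simply-connected, and that $h$ is a diffeomorphism outside a compact subset of $\Int Z$. Then $H^3(Z,\partial Z;\Z/2)=0$. Apply (S1) and (S2) to $h|_Z$.
\end{proof}

\begin{prop}\label{prop:stable}
Let $f$ be an orientation-preserving self-homeomorphism of a closed, connected, oriented, smooth $4$-manifold $X$. If $\cs(f)=0$, then $f$ is stably smoothable.
\end{prop}

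\begin{proof}
Let $\sigma$ be the smooth structure on $X$. Choose concentric smooth balls $B_1\subset\Int B_2$ with centre $p$, and isotope $f$ to be the identity near $B_2$. All connected sums will be formed inside $B_1$. By (S3), the restrictions $\sigma_0$ and $\sigma_1$ of $\sigma$ and $f^*\sigma$ to $X\sm\{p\}$ are joined by the fibres $\sigma_t$ of a smooth submersion.

A \emph{model} for $\sigma_t$ is a smooth structure on $X\#k(S^2\times S^2)$ that agrees with $\sigma_t$ on $X\sm B_1$. Models exist for all large $k$. Indeed, choose a compact, connected neighbourhood $Z\subset\Int B_1$ of $p$ whose boundary is a $\sigma_t$-smooth hypersurface. Then $\ks(Z)=\ks(X)=0$, and (S1) applies to $Z$.

Fix $t_0$, and a compact neighbourhood of $X\sm\Int B_2$ in $X\sm B_1$. For $t$ near $t_0$, the flow of a lift of $\partial/\partial t$ gives an isotopy of embeddings of this neighbourhood into $X\sm B_1$. These embeddings are smooth from $\sigma_{t_0}$ to $\sigma_t$. By \cite{EK71}, near $X\sm\Int B_2$ they agree with an ambient isotopy $h_t$ supported in $X\sm B_1$. For any models of $\sigma_{t_0}$ and $\sigma_t$ with the same $k$, Lemma~\ref{lem:local} applies to $h_t$ as a map from the first to the second. Hence the identity map between the two models is stably smoothable.

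By compactness of $[0,1]$, for large $k$ the identity map between any models of $\sigma_0$ and $\sigma_1$ is stably smoothable. Take the first model to be the standard structure on $X\#k(S^2\times S^2)$, and the second to be its pull-back by $f\#\Id$.
\end{proof}

\section{Loops of equivariant maps}\label{sec:loops}

\subsection{Definitions}

Let $G$ be a finite group, acting trivially on $S^1$. The equivariant stable cohomotopy ring $\pi_G^0(S^1)$ consists of stable homotopy classes of free loops of based $G$-maps $S^U\to S^U$, where $U$ is an orthogonal representation. A loop $h$ of $G$-maps from the unit sphere $S(U)$ to itself defines, by radial extension, a class $[h]\in\pi_G^0(S^1)$.

A \emph{$G$-cover} is a finite covering space $P\to S^1$ with a fibrewise $G$-action. Equivalently, it is a finite $G$-set together with a $G$-automorphism, the monodromy. The fibrewise Pontryagin--Thom construction gives a class $[P]\in\pi_G^0(S^1)$, additive under disjoint union. We use three standard facts.
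\begin{enumerate}
\item[(E1)] Every element of $\pi_G^0(S^1)$ is a difference $[P]-[P']$.
\item[(E2)] The construction commutes with restriction along group homomorphisms. The homomorphism $\Phi^H$, which restricts a map to the $H$-fixed spheres, sends $[P]$ to $[P^H]$.
\item[(E3)] The unit map $\pi_G^0(S^1)\to KO_G(S^1)$ sends $[P]$ to the bundle of real functions on the fibres of $P$.
\end{enumerate}
Fact (E1) follows from the Segal--tom Dieck splitting, or the equivariant Barratt--Priddy--Quillen theorem \cite{Seg71,tD75,GM17}. Explicitly, $\pi_G^0(S^1)$ has one summand $\Z\oplus\Z/2\oplus(N_GH/H)^{\mathrm{ab}}$ for each conjugacy class of subgroups $H$. This summand is generated by the covers with fibre $G/H$ and by the cover whose monodromy exchanges two copies of $G/H$. Fact (E2) is immediate from the construction. Fact (E3) says that the $KO$-theory transfer of a finite covering is the direct image.

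\begin{definition}
Let $H\leq G$ and $\alpha\in\pi_G^0(S^1)$. Let $\theta_H(\alpha)\in\Z/2$ be $w_1$ of the $H$-invariant part of the image of $\alpha$ in $KO_G(S^1)$. Write $\eta:=\theta_{\{1\}}$ and $\eta_H:=\eta\circ\Phi^H$.
\end{definition}

Both $\theta_H$ and $\eta_H$ are additive, and they depend only on the restriction of $\alpha$ to $H$. By (E2) and (E3),
\begin{equation}\label{eq:parity}
\begin{split}
\eta_H[P]&=\text{the parity of the monodromy of }P^H,\\
\theta_H[P]&=\text{the parity of the monodromy of }P/H.
\end{split}
\end{equation}
For the trivial group, $(\deg,\eta)$ is the usual isomorphism $\pi^0(S^1)\cong\Z\oplus\pi_1^s$. Thus $\eta$ is additive under composition of loops of maps of odd degree. Since the $J$-homomorphism is an isomorphism on $\pi_1$, a loop in $O(m)$ with $m\geq3$ has $\eta=0$ if and only if it is null-homotopic.

\subsection{Two parity lemmas}

Let $Q_8\subset Sp(1)$ be the quaternion group.

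\begin{lem}\label{lem:free}
Suppose that a central involution $z\in G$ acts as $-1$ on $U$, and let $h$ be a loop of $G$-maps $S(U)\to S(U)$. Then $[h]=1+[P]-[P']$, where $z$ acts freely on $P$ and $P'$. If $G$ is $\Z/4$ or $Q_8$, then $\deg h\equiv1\pmod4$. If $G=Q_8$, then $\eta[h]=0$.
\end{lem}

\begin{proof}
Write $[h]=[P_0]-[P_0']$. Since $U^z=0$, we have $[P_0^z]-[(P_0')^z]=\Phi^{\langle z\rangle}[h]=1$ in $\pi^0_{G/\langle z\rangle}(S^1)$, and hence also in $\pi_G^0(S^1)$. Take $P=P_0\sm P_0^z$ and $P'=P_0'\sm(P_0')^z$.

If $G$ is $\Z/4$ or $Q_8$, then every non-trivial subgroup contains $z$. So $G$ acts freely on $P$ and $P'$, which gives the congruence. Every translation of $Q_8$ is an even permutation, and so is the exchange of two copies of $Q_8$. This proves the last claim.
\end{proof}

Now let $\tau$ be complex conjugation on $\CC^m=\R^m\otimes\CC$. Together with the scalar $i$ it generates a dihedral group $\langle i,\tau\rangle$ of order eight. Put $H=\{\pm1,\pm i\tau\}$. For a loop $h$ of $\langle i,\tau\rangle$-equivariant self-maps of $S(\CC^m)$, define
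\[
\nu(h):=\eta_{\langle\tau\rangle}[h]+\theta_H[h]\in\Z/2.
\]
This is invariant under $\langle i,\tau\rangle$-equivariant homotopy.

\begin{lem}\label{lem:bridge}
Let $I$ be an orthogonal complex structure on $\R^m$, extended complex linearly to $\CC^m$. Suppose that $h$ also commutes with $I$. Then $h$ restricts to a loop $h^{1,0}$ of self-maps of the unit sphere of $\{v\in\CC^m\mid Iv=iv\}$, and $\nu(h)=\eta[h^{1,0}]$.
\end{lem}

\begin{proof}
The group $G=\langle i,\tau,I\rangle$ has order $16$, its centre is $\langle I\rangle$, and $G/\{\pm1\}\cong(\Z/2)^3$. Put $g=-iI$. The fixed space of $g$ is $\{Iv=iv\}$, so $h^{1,0}$ is defined and $\eta[h^{1,0}]=\eta_{\langle g\rangle}[h]$. By Lemma~\ref{lem:free}, it suffices to show that
\begin{equation}\label{eq:relation}
\eta_{\langle g\rangle}[P]+\eta_{\langle\tau\rangle}[P]+\theta_H[P]=0
\end{equation}
for every $G$-cover $P$ on which $-1$ acts freely.

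The non-central involutions of $G$ form three conjugacy classes, $\{\pm\tau\}$, $\{\pm i\tau\}$ and $\{\pm g\}$. Involutions from different classes anticommute, and every element of order four has square $-1$. So a non-trivial subgroup that avoids $-1$ is generated by a single non-central involution. The possible orbits $O$ in a fibre of $P$ are therefore as follows.
\[
\begin{array}{c|ccc}
O&|O^g|&|O^\tau|&O/H\\ \hline
G\ \text{ or }\ G/\langle i\tau\rangle&0&0&G/H\cong(\Z/2)^2\\
G/\langle g\rangle&4&0&G/\langle H,g\rangle\cong\Z/2\\
G/\langle\tau\rangle&0&4&G/\langle H,\tau\rangle\cong\Z/2
\end{array}
\]
By \eqref{eq:parity}, the left side of \eqref{eq:relation} is a homomorphism on the automorphism group of the fibre, evaluated on the monodromy. That group is generated by exchanges of isomorphic orbits and by automorphisms of single orbits. An exchange contributes zero, because all the sets in the table have even cardinality.

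In the first row, an automorphism of $O$ acts on $O/H$ by a translation of $(\Z/2)^2$, which is even. In the other two rows, the automorphism group of $O$ is cyclic of order four, generated by $I$. The element $I$ permutes the four fixed points cyclically, which is odd. It lies in neither $\langle H,g\rangle=H\cup\{\pm g,\pm I\tau\}$ nor $\langle H,\tau\rangle=\langle i,\tau\rangle$. So it also exchanges the two points of $O/H$, and the two odd contributions cancel.
\end{proof}

\subsection{Bundles over a cylinder}

Let $C=S^1\times[0,3]$, with coordinates $(s,t)$. We call $t\in[0,1]\cup[2,3]$ the \emph{outer part} of $C$, and $t\in[1,2]$ the \emph{middle part}.

\begin{definition}\label{def:omega}
Let $V\to C$ be a Euclidean vector bundle with orthogonal $\HH$-module structures over $t=0$ and $t=3$. Each end has an $\HH$-linear trivialisation, unique up to homotopy because the symplectic groups are connected and simply-connected. Extend the trivialisation at $t=0$ to a real trivialisation over $C$. At $t=3$ it differs from the $\HH$-linear one by a loop in an orthogonal group. Set $\omega(V)=0$ if this loop is null-homotopic, and $\omega(V)=1$ otherwise.
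\end{definition}

The invariant $\omega(V)\in\Z/2$ is additive under direct sums.

\begin{prop}\label{prop:cylinder}
Let $V^+$ and $V^-$ be bundles of equal rank as in Definition~\ref{def:omega}, with orthogonal complex structures $I$ over $t=1$ and $t=2$. Suppose that there are continuous fibrewise maps
\[
\psi\colon S(V^+)\to S(V^-)\quad\text{and}\quad h\colon S(V^+\otimes\CC)\to S(V^-\otimes\CC),
\]
defined over the outer and middle parts respectively, such that:
\begin{enumerate}
\item $\psi$ is $Q_8$-equivariant over $t=0$ and $t=3$;
\item $h$ commutes with $i$ and with complex conjugation;
\item over $t=1$ and $t=2$, the map $h$ commutes with $I$, and $h\circ\iota=\iota\circ\psi$, where $\iota(v)=(v\otimes1-Iv\otimes i)/\sqrt2$.
\end{enumerate}
Then $\omega(V^+)=\omega(V^-)$.
\end{prop}

\begin{proof}
We may assume that the rank $m$ is positive. Choose orthogonal trivialisations of $V^\pm$ over $C$ that are $\HH$-linear at $t=0$. Fix two orthogonal complex structures on $\R^m$ inducing opposite orientations. Complex bundles over a circle are trivial, and $\pi_1U(m/2)\to\pi_1SO(m)$ is onto. So, after deforming the trivialisations near $t=1$ and $t=2$, each of the four structures $I$ is constant and equal to one of the two fixed ones. Now $\psi_t$ and $h_t$ are loops of self-maps of $S(\R^m)$ and $S(\CC^m)$.

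We claim that $V^+$ and $V^-$ have the same constant complex structure at $t=1$. By Lemma~\ref{lem:free}, $\deg\psi_1=\deg\psi_0\equiv1\pmod4$. The map $\iota$ is an isometry onto $\{Iv=iv\}$ with $\iota(Iv)=i\iota(v)$, so $\psi_1$ intertwines the complex structures. If these were different, we could compose $\psi_1$ with an orientation-reversing isometry to get a $\Z/4$-equivariant self-map of degree $-1$ modulo $4$. This contradicts Lemma~\ref{lem:free}, and proves the claim.

It follows that the restriction of $h_1$ to the real sphere $S(\R^m)$ is a $\Z/4$-equivariant self-map, so it has degree $1$ modulo $4$. The restriction of $h_2$ has the same degree. By the argument just given, $V^+$ and $V^-$ also have the same complex structure at $t=2$.

Thus Lemma~\ref{lem:bridge} applies to both $h_1$ and $h_2$. Together with Lemma~\ref{lem:free} and homotopy invariance, it gives
\[
0=\eta[\psi_0]=\eta[\psi_1]=\nu(h_1)=\nu(h_2)=\eta[\psi_2]=\eta[\psi_3].
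\]
Finally, $\psi_3=A_-\circ\psi'\circ A_+^{-1}$, where $\psi'$ is a loop of $Q_8$-equivariant self-maps and $A_\pm$ are the loops of Definition~\ref{def:omega} for $V^\pm$. All the degrees are odd and $\eta[\psi']=0$. Hence $\eta[\psi_3]=\omega(V^+)+\omega(V^-)$.
\end{proof}

\section{The divisibility theorem}\label{sec:div}

\subsection{A path of flat connections}

The orientation-preserving subgroup $\Gamma_0\subset\Gamma$ is free abelian on $x^2$ and $d:=x^{-1}y$, and $xdx^{-1}=d^{-1}$. For $t$ in the outer part, define $\rho_t\colon\Gamma\to U(1)\subset Sp(1)$ by
\begin{align*}
\rho_t(x)=\rho_t(y)&=e^{i\pi t/2}&&(0\leq t\leq1),\\
\rho_t(x)=-\rho_t(y)&=e^{i\pi(3-t)/2}&&(2\leq t\leq3).
\end{align*}
For $1\leq t\leq2$, define a character $\lambda_t\colon\Gamma_0\to U(1)$ by
\[
\lambda_t(x^2)=-1,\qquad\lambda_t(d)=e^{i\pi(t-1)}.
\]
We have $\lambda_t(x\gamma x^{-1})=\overline{\lambda_t(\gamma)}$ for $\gamma\in\Gamma_0$. So $\lambda_t$ extends to a homomorphism $\rho_t'\colon\Gamma\to Sp(1)$ with $\rho_t'(x)=-j$. Put
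\[
\kappa=(1+ji)/\sqrt2,\qquad\rho_t=\kappa^{-1}\rho_t'\kappa\quad(1\leq t\leq2).
\]
Since $\kappa i\kappa^{-1}=-j$, the two definitions of $\rho_t$ agree at $t=1$ and $t=2$. At these two times $\lambda_t=\rho_t|_{\Gamma_0}$.

We have obtained a path of homomorphisms $\rho_t\colon\Gamma\to Sp(1)$, for $t\in[0,3]$. The path $\rho_t(x)$ starts and ends at $1$, while $\rho_t(y)$ runs from $1$ to $-1$.

\subsection{The index}

Let $p\colon E\to S^1$ be a smooth bundle with closed $4$-dimensional fibres $X_s$ and spin total space, and let $u\colon E\to K$ be any map. The bounding spin structure on $S^1$ determines a spin structure on the vertical tangent bundle. Choose a fibrewise metric. The spinor bundles $S^\pm$ are left $\HH$-modules, and the action of $\HH$ commutes with the Dirac operator $D$ and with Clifford multiplication by real forms.

Let $\widehat X_s\to X_s$ be the $\Gamma$-cover pulled back by $u$. Let $\Gamma'$ be $\Gamma$ or $\Gamma_0$, and let $\rho\colon\Gamma'\to Sp(1)$ be a homomorphism. We write $\cU_s^\pm(\rho)$ for the space of sections $\phi$ of $S^\pm$ over $\widehat X_s$ such that
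\[
\gamma^*\phi=\rho(\gamma)\phi\quad\text{for all }\gamma\in\Gamma'.
\]
We complete $\cU^+_s(\rho)$ in $L^2_3$ and $\cU^-_s(\rho)$ in $L^2_2$, with the measure on $\widehat X_s/\Gamma'$ scaled to have total mass one.

The operators $D\colon\cU_s^+(\rho_t)\to\cU_s^-(\rho_t)$ form a family of real Fredholm operators over $C$. The family is complex linear over the outer part. It is $\HH$-linear over the two ends, because $\rho_0$ and $\rho_3$ are central. Its index is therefore a difference of bundles as in Definition~\ref{def:omega}, and $\omega(\ind D)\in\Z/2$ is defined.

\begin{prop}\label{prop:index}
If $[E,u]=[K3\times(ax+by)]$ in $\Omega_5^{\Spin}(K)$, with $a,b\in\Z$, then $\omega(\ind D)\equiv b\pmod2$.
\end{prop}

\begin{proof}
We first show that $\omega(\ind D)$ is the value at $[E,u]$ of a homomorphism $\Omega_5^{\Spin}(K)\to\Z/2$. Let $\Theta$ be the graph obtained from $(Q_8/\{\pm1\})\times[0,3]$ by collapsing each end to a point. The homomorphisms $q\rho_tq^{-1}$ form a family parametrised by $[q,t]\in\Theta$. Letting them act on $\HH$ from the left gives a bundle $L\to K\times\Theta$ of right $\HH$-modules. Left multiplication makes $L$ a $Q_8$-equivariant bundle, so it defines a class
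\[
[L]\in KSp_{Q_8}(K\times\Theta)=KO^4_{Q_8}(K\times\Theta).
\]
The fibrewise Dirac operators on $u^*L\otimes_\HH S^\pm$ form a $Q_8$-equivariant real family over $S^1\times\Theta$. Its restriction to the edge $q=1$ is our family over $C$.

The index theorem for real families \cite{AS71} says that the index of this family is the Gysin image
\[
p_!(u^*[L])\in KO_{Q_8}(S^1\times\Theta)=KO_{Q_8}(\Theta)\oplus KO^{-1}_{Q_8}(\Theta).
\]
(This is the equivariant form of the theorem. Here the group acts only on the extra parameter and on the coefficients, so it commutes with each step of the proof.) The projection to the second summand is the Gysin map of $S^1$. So the second component of the index is the Gysin image of $u^*[L]$ under $E\to\mathrm{pt}$, which is an additive spin bordism invariant of $(E,u)$.

Given a $Q_8$-bundle over $S^1\times\Theta$, we may take the subbundle on which $-1\in Q_8$ acts as $-1$, restrict it to $C$, and apply $\omega$. This defines a homomorphism $KO_{Q_8}(S^1\times\Theta)\to\Z/2$ that vanishes on the first summand and takes the index to $\omega(\ind D)$. This proves the first claim.

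It remains to treat $E=K3\times S^1$ with $u=\gamma\circ p$, where $\gamma$ is $x$ or $y$. For a hyperk\"ahler metric, the untwisted Dirac operator has kernel $\HH$ and no cokernel. So the index bundle over $C$ has fibre $\HH$, and its sections are the functions $v\colon\R\times[0,3]\to\HH$ with $v(s+1,t)=\rho_t(\gamma)v(s,t)$. The module structures at the ends are given by left multiplication.

As $Sp(1)$ is simply-connected, we may replace $\rho_t(\gamma)$ by any path with the same endpoints. For $\gamma=x$ take the constant path, which gives $\omega=0$. For $\gamma=y$ take $e^{i\pi t/3}$. Then the sections $e^{i\pi st/3}v$, for $v\in\HH$, trivialise the bundle over $C$, and do so $\HH$-linearly at $t=0$. At $t=3$ an $\HH$-linear trivialisation is given by the sections $ve^{i\pi s}$. The two differ by the loop $v\mapsto e^{i\pi s}ve^{-i\pi s}$, for $0\leq s\leq1$. This is one full rotation of the plane spanned by $j$ and $ij$, so $\omega=1$.
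\end{proof}

\subsection{The Seiberg--Witten map}

\begin{prop}\label{prop:vanishing}
If $b_2(\wt X_s)=0$, then $\omega(\ind D)=0$.
\end{prop}

\begin{proof}
We will produce the maps required by Proposition~\ref{prop:cylinder}. Note that $b_2(X_s)=0$ as well, so $D$ has numerical index zero.

\emph{The non-linear map.} Let $\chi\colon\Gamma'\to U(1)$ be a character, and put $X'=\widehat X_s/\Gamma'$, which is $X_s$ or $\wt X_s$. For $\phi\in\cU_s^+(\chi)$ and an imaginary $1$-form $a$ on $X'$, the Seiberg--Witten equations for the spin structure twisted by $\chi$ read
\[
D\phi+a\cdot\phi=0,\qquad d^+a=q(\phi).
\]
Here $q(\phi)$ is the imaginary self-dual form on $X'$ that corresponds to $(\phi\phi^*)_0$, suitably normalised. Since $b_2(X')=0$, the operator $d^+$ is an isomorphism from coexact $1$-forms to self-dual $2$-forms. So the second equation has a unique coexact solution $a(\phi)$, of class $L^2_4$. Define
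\[
F=D+Q\colon\cU_s^+(\chi)\to\cU_s^-(\chi),\qquad Q(\phi)=a(\phi)\cdot\phi.
\]
The following hold uniformly for $(s,\chi)$ in a compact family.
\begin{enumerate}
\item[(a)] The map $Q$ is continuous and takes bounded sets to precompact sets. Indeed, it takes them to bounded sets in $L^2_3$.
\item[(b)] The zero set of $F$ is bounded. A zero gives a solution of the Seiberg--Witten equations with $a$ coexact. The Weitzenb\"ock formula bounds $\phi$ in $C^0$, and elliptic bootstrapping then bounds all Sobolev norms; see \cite[Sec.~3]{BF04}.
\end{enumerate}
The map $F$ commutes with $U(1)$, with deck transformations, and with the inclusion $\cU_s^\pm(\chi)\subset\cU_s^\pm(\chi|_{\Gamma_0})$. It also commutes with $j\colon\cU_s^\pm(\chi)\to\cU_s^\pm(\overline\chi)$, because $q(j\phi)=-q(\phi)$ and $j$ anticommutes with Clifford multiplication by imaginary forms.

\emph{The middle part.} For $1\leq t\leq2$, both $j$ and $x^*$ exchange $\cU_s^\pm(\lambda_t)$ and $\cU_s^\pm(\overline{\lambda_t})$. So $\tau:=jx^*$ is an antilinear isometry of $\cU_s^\pm(\lambda_t)$. It commutes with $F$, and $\tau^2=j^2\lambda_t(x^2)=1$. Its fixed space is given by $x^*\phi=-j\phi$, so it equals $\cU_s^\pm(\rho_t')=\kappa\,\cU_s^\pm(\rho_t)$. We therefore have an isometry
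\begin{equation}\label{eq:complexify}
\cU_s^\pm(\rho_t)\otimes_\R\CC\xrightarrow{\ \cong\ }\cU_s^\pm(\lambda_t),\qquad\phi\otimes\zeta\mapsto\zeta\kappa\phi.
\end{equation}
It commutes with $D$ and takes complex conjugation to $\tau$. Let $\wt F=D+\wt Q$ be the map on the left side of \eqref{eq:complexify} that corresponds to $F$. Then $\wt F$ commutes with $i$ and with conjugation.

\emph{The junctions.} Let $t=1$ or $t=2$, and let $I$ be left multiplication by $i$ on $\cU_s^\pm(\rho_t)$. As $\rho_t(x)=i$, the isometry \eqref{eq:complexify} takes $I\otimes1$ to $x^*$. So $\wt F$ commutes with $I$. Moreover, \eqref{eq:complexify} sends $\iota(\phi)$ to
\[
\tfrac1{\sqrt2}(\kappa-i\kappa i)\phi=\phi.
\]
Thus $\iota$ corresponds to the inclusion $\cU_s^\pm(\rho_t)\subset\cU_s^\pm(\lambda_t)$, and $\wt F\circ\iota=\iota\circ F$.

\emph{Finite-dimensional approximation.} We use $F$ on $\cU_s^+(\rho_t)$ over the outer part, and $\wt F$ on its complexification over the middle part. By (b), we can choose $R>0$ larger than the norms of all their zeros. A Fredholm family plus a compact map is proper on closed bounded sets. So, for some $\varepsilon>0$, both maps have norm at least $\varepsilon$ on the spheres of radius $R$.

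The orthogonal, unitary and symplectic groups of Hilbert space are contractible \cite{Kui65}. Hence the Hilbert bundle $\cU_s^-(\rho_t)$ over $C$ has an isometric trivialisation with fibre $\ell^2(\HH)$ that is $\HH$-linear at $t=0,3$ and complex linear at $t=1,2$. Let $V^-$ be the subbundle $C\times\HH^l$. Let $\Pi$ be the orthogonal projection onto $V^-$, and also its complexification.

For large $l$, the subbundle $V^-$ is transverse to the image of $D$. Then $V^+:=D^{-1}(V^-)$ is a vector bundle of the same rank, and $\ind D=V^+-V^-$. Both bundles inherit the $\HH$-module structures at $t=0,3$ and the complex structures at $t=1,2$. By (a), for large $l$ both $(1-\Pi)Q$ and $(1-\Pi)\wt Q$ have norm less than $\varepsilon$ on the spheres of radius $R$. On $V^+$ we have $\Pi F=F-(1-\Pi)Q$, and similarly for $\wt F$. So we can define
\[
\psi(v)=\frac{\Pi F(Rv)}{\|\Pi F(Rv)\|},\qquad h(v)=\frac{\Pi\wt F(Rv)}{\|\Pi\wt F(Rv)\|}
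\]
on $S(V^+)$ over the outer part and on $S(V^+\otimes\CC)$ over the middle part, respectively. The projection $\Pi$ commutes with $\iota$ and with all the symmetries required in Proposition~\ref{prop:cylinder}. That proposition gives $\omega(V^+)=\omega(V^-)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
By Lemma~\ref{lem:bordism}, we can write $[E,u]=[K3\times(ax+by)]$. Propositions~\ref{prop:index} and~\ref{prop:vanishing} show that $b$ is even. Now compose $u$ with a homotopy equivalence of $K$ that exchanges $x$ and $y$. This does not change $\wt X$, so $a$ is even as well.
\end{proof}

\section{Constructing examples}\label{sec:examples}

\subsection{A sufficient condition for non-smoothability}

\begin{prop}\label{prop:criterion}
Let $X$ be a closed, connected, spin, smooth $4$-manifold, let $u\colon X\to K$ be a map, and let $c\in\pi_1(X)$ have order two. Suppose that:
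\begin{enumerate}
\item $b_2(\wt X)=0$;
\item $[c]$ is divisible by two in $H_1(X)$;
\item every $\delta\in H_1(X)$ with $2\delta=[c]$ has $u_*\delta\neq0$.
\end{enumerate}
Then the homeomorphism $f$ of Proposition~\ref{prop:construction} is homotopic to the identity, has $\cs(f)=0$, and is stably smoothable. It is not pseudo-isotopic to a diffeomorphism for any smooth structure on $X$.
\end{prop}

\begin{proof}
The first statement follows from (2) and Propositions~\ref{prop:construction} and~\ref{prop:stable}.

Suppose that $f$ is pseudo-isotopic to a diffeomorphism $g$ of some smooth structure on $X$. The pseudo-isotopy gives a homeomorphism $T_g\cong T_f$ that is the identity on a fibre. Use it to move the spin structure and the retraction $r$ to the smooth manifold $T_g$. Then $[T_g,r]\in\Omega_5^{\Spin}(X)$ maps to $[M_8\times c]$ in topological bordism.

Choose $\delta_0$ with $2\delta_0=[c]$. The class $[K3\times\delta_0]$ also maps to $-[M_8\times c]=[M_8\times c]$. By Lemma~\ref{lem:bordism}(2), we get $[T_g,r]=[K3\times\delta]$ for some $\delta$ with $2\delta=[c]$. Since $4\delta=0$, hypothesis (3) forces $u_*\delta=x-y$. So $[T_g,u\circ r]$ is not divisible by two in $\Omega_5^{\Spin}(K)$. But $u\circ r$ restricts to $u$ on a fibre, so by (1) this contradicts Theorem~\ref{thm:3}.
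\end{proof}

\subsection{A family from surgery on a circle}

Let $x,y,z$ be free generators of the fundamental group of $\#^3(S^1\times S^3)$, and put $c=x^2y^{-2}z^2$. Let $X_1$ be the result of surgery on a circle representing $c^2$, framed so that the spin structure extends. Then
\[
\pi_1(X_1)=\langle x,y,z\mid(x^2y^{-2}z^2)^2\rangle,\qquad\chi(X_1)=-2.
\]
Let $u\colon X_1\to K$ induce $x\mapsto x$, $y\mapsto y$ and $z\mapsto1$.

\begin{proof}[Proof of Theorem~\ref{thm:1}]
We check the hypotheses of Proposition~\ref{prop:criterion}, first for $X_1$. We have $H_1(X_1)\cong\Z^2\oplus\Z/4$, with torsion subgroup generated by $\delta_0=x-y+z$. Since $[c]=2\delta_0\neq0$, the element $c$ has order exactly two, and (2) holds. The solutions of $2\delta=[c]$ are $\pm\delta_0$. Both map to $x-y\neq0$, so (3) holds.

Let $\Q^w$ be the rank one local system on $X_1$ on which $x$ and $y$ act by $-1$ and $z$ acts by $1$. Write $b_i^w=\dim H^i(X_1;\Q^w)$, so that $b_2(\wt X_1)=b_2(X_1)+b_2^w$. From $b_1(X_1)=2$ and $\chi(X_1)=-2$ we get $b_2(X_1)=0$.

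A crossed homomorphism $\alpha$ from the free group on $x,y,z$ to $\Q^w$ vanishes on $x^2$ and $y^2$, and so takes the value $4\alpha(z)$ on $c^2$. Hence the crossed homomorphisms of $\pi_1(X_1)$ form a $2$-dimensional space. The principal ones form a line, so $b_1^w=1$. As $b_0^w=0$, Poincar\'e duality gives $-2=\chi(X_1)=b_2^w-2b_1^w$. Thus $b_2^w=0$, and (1) holds.

For $X_n=\#^nX_1$, take $c$ in the first summand, and precompose $u$ with the map that collapses the other summands. Then $\wt X_n$ is the connected sum of $\wt X_1$ and $2(n-1)$ copies of $X_1$, so all three hypotheses still hold. The manifolds $X_n$ are distinguished by $b_1(X_n)=2n$.
\end{proof}

\begin{remark}
Consider the group of mapping classes of $X_n$ that are homotopically trivial and stably smoothable. Its smoothable elements form a subgroup of index at least $2^n$. To see this, apply Proposition~\ref{prop:construction} inside each summand, to get homeomorphisms $g_1,\dots,g_n$ with disjoint supports. For $e\in\{0,\pm1\}^n$, the mapping torus of $\prod g_i^{e_i}$ is obtained by inserting a copy of $W$ or its reflection into each summand with $e_i\neq0$. It therefore represents $[M_8\times\sum e_ic_i]$, where $c_i$ is the copy of $c$ in the $i$-th summand. If $e_i\neq0$, the proof of Proposition~\ref{prop:criterion}, with $u$ defined using the $i$-th summand, shows that this product is non-smoothable. So the $2^n$ products with $e\in\{0,1\}^n$ lie in different cosets.
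\end{remark}

\begin{remark}
Our obstruction is invariant under pseudo-isotopy, and it needs an infinite fundamental group. It does not decide whether there are examples as in Theorem~\ref{thm:1} with finite fundamental group, or whether a non-smoothable homeomorphism can be pseudo-isotopic to the identity.
\end{remark}

\section{Non-product cobordisms}\label{sec:cob}

\subsection{The bordism class of a smoothing}

Let $Y$ be a closed, connected, spin, smooth $4$-manifold. By \cite[Essay~IV, Thm.~10.1]{KS77}, the smooth structures on $Y\times[0,1]$ that are standard near the boundary are classified up to isotopy by
\[
H^3(Y\times[0,1],Y\times\{0,1\};\Z/2)\cong H_2(Y;\Z/2).
\]
Let $W_\alpha$ be the smoothing that corresponds to $\alpha\in H_2(Y;\Z/2)$. Let $E_\alpha$ be the smoothing of $Y\times S^1$ obtained by identifying its ends. We give $E_\alpha$ the spin structure that extends over the topological manifold $Y\times D^2$.

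\begin{lem}\label{lem:smoothing}
Let $u\colon Y\to K$ be a map with $u_*\alpha\neq0$ in $H_2(K;\Z/2)$, and extend it to $E_\alpha$ by projection. Then $[E_\alpha,u]$ is the element of order two in $\Omega_5^{\Spin}(K)$.
\end{lem}

\begin{proof}
The class vanishes in topological bordism, so by Lemma~\ref{lem:bordism} it has order at most two. Suppose that it is zero. Join a smooth spin null-bordism of $(E_\alpha,u)$ to $Y\times D^2$ by a topological collar. We get a closed, spin, topological $6$-manifold $Z$ with a map $u\colon Z\to K$. It is smooth outside the collar, and $\ks(Z)$ is Poincar\'e dual to the image of $\alpha$.

Make $u$ transverse to an orientation-reversing circle in $K$, and then to a point on that circle \cite[Thm.~9.5A]{FQ90}. The preimage of the point is a closed, spin, topological $4$-manifold $M$ with trivial normal bundle. We have
\[
\ks(M)=\langle\ks(Z),[M]\rangle=\alpha\cdot[M]=1,
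\]
because $u_*\alpha\neq0$. So the signature of $M$ is $8$ modulo $16$ \cite[Sec.~10.2]{FQ90}. On the other hand, cutting the preimage of the circle along $M$ gives an oriented bordism from $M$ to $-M$. Hence $M$ has signature zero, a contradiction.
\end{proof}

\subsection{A sphere bundle over a surface}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let $\Sigma=\#^3\mathbb{RP}^2=K\#\mathbb{RP}^2$, with $\pi_1(\Sigma)=\langle x,y,z\mid x^2y^{-2}z^2\rangle$. The manifold $Y$ is a hypersurface in $\R^5$, so it is spin. It is the sphere bundle of a rank three vector bundle over $\Sigma$, so it has a section. Let $\alpha$ be the class of a section, and let $u\colon Y\to\Sigma\to K$ collapse the $\mathbb{RP}^2$-summand. Then $u_*\alpha\neq0$. By Lemma~\ref{lem:smoothing}, $[E_\alpha,u]$ is not divisible by two.

If $W_\alpha$ were diffeomorphic to a product, then $E_\alpha$ would fibre smoothly over $S^1$. So it suffices to rule out a smooth fibration $E_\alpha\to S^1$. We may assume that its fibre $X$ is connected. Let $(a,k)\in H^1(Y)\oplus\Z=H^1(Y\times S^1)$ be the class of the fibration. Then $X$ is homotopy equivalent, over $E_\alpha$, to the corresponding infinite cyclic cover.

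If $k=0$, this cover is the product of $S^1$ and an infinite cyclic cover of $Y$. Its rational homology is infinite-dimensional, because $\chi(Y)=-2\neq0$. This is impossible, so $k\neq0$.

It follows that $X$ is homotopy equivalent, over $Y$, to the $|k|$-fold cyclic cover of $Y$ defined by $a$. Hence $\wt X$ is homotopy equivalent to the pull-back of $Y\to\Sigma$ to a finite regular cover $\Sigma'\to\Sigma$. This cover is defined by $a$ modulo $k$ and by the orientation character of $K$. Both vanish on the loop $xy^{-1}z$, which is torsion in $H_1(\Sigma)$. That loop reverses the orientation of $\Sigma$, so every component of $\Sigma'$ is non-orientable.

Since $Y$ is orientable, the second rational cohomology of the $2$-sphere fibres forms the orientation local system $\Q^{w_1}$ of the base. Both $H^2(\Sigma';\Q)$ and $H^0(\Sigma';\Q^{w_1})$ vanish. The Serre spectral sequence gives $b_2(\wt X)=0$, which contradicts Theorem~\ref{thm:3}.
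\end{proof}

\end{document}
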